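\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\dv}{div}
\def\eps{\varepsilon}
\def\na{\nabla}
\def\p{\partial}
\def\les{\lesssim}
\def\Rr{\mathbb{R}}
\def\B{\dot B_{\infty,1}}
\def\D{\dot\Delta}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\jr{\llbracket\rho\rrbracket}
\numberwithin{equation}{section}

\title[Large global solutions of the Muskat problem]{Global solutions of the Muskat problem in $\dot B^1_{\infty,1}$: the optimal size of the data at large viscosity contrast}
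\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the Muskat problem for two fluids with viscosities $\mu^\pm$, in any dimension. H.~Q.~Nguyen proved that it is globally well-posed on a small ball of the scaling invariant space $\B^1$. We prove the same conclusion on the ball of radius $\delta(1+|\log(\mu^+/\mu^-)|)$, where $\delta$ depends only on the dimension. The logarithm is optimal: at large contrast, well-posedness fails on the ball of radius $C|\log(\mu^+/\mu^-)|$. The proof rests on estimates for the transmission problem and for the one-phase flow whose constants are a single exponential of the Besov norm.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The Muskat problem}
Two immiscible fluids, with constant densities $\rho^+<\rho^-$ and viscosities $\mu^\pm$, fill a porous medium $\Rr^{d+1}$. They occupy the regions $\Omega^\pm=\{\pm(y-\eta(x,t))>0\}$ on the two sides of the graph $\Sigma$ of $\eta(\cdot,t)$. Let $e$ be the upward unit vector and $N=(-\na\eta,1)$. The velocities and pressures obey
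\begin{equation}\label{darcy}
\begin{cases}
\mu^\pm u^\pm+\na_{x,y}p^\pm=-\rho^\pm e,\quad \dv_{x,y}u^\pm=0&\text{in }\Omega^\pm,\\
p^+=p^-,\quad \p_t\eta=u^+\cdot N=u^-\cdot N&\text{on }\Sigma.
\end{cases}
\end{equation}
We require $u^\pm$ to be bounded and to tend to zero uniformly as $|y-\eta(x,t)|\to\infty$. In the one-phase problem $\mu^+=\rho^+=0$, $p^+=0$, and there is no $u^+$. We write
\[
\jr=\rho^--\rho^+,\qquad \kappa=\frac{\jr}{\mu^++\mu^-},\qquad A=\frac{\mu^--\mu^+}{\mu^-+\mu^+},\qquad \eps=\frac{\mu^+}{\mu^-}.
\]
The \emph{Rayleigh--Taylor condition} asks that
\[
g:=\jr^{-1}(\na_{x,y} p^+-\na_{x,y} p^-)\cdot N=1+A\kappa^{-1}\p_t\eta
\]
have a positive lower bound. It is automatic for equal viscosities. Otherwise it is a nonlocal restriction on $\eta$.

\subsection{Main result}
The problem is invariant under $\eta\mapsto\lambda^{-1}\eta(\lambda x,\lambda t)$. For arbitrary viscosities, local well-posedness under the Rayleigh--Taylor condition is known in all subcritical Sobolev spaces \cite{NP,MP}. For $d=1$ it was recently obtained in the critical spaces $B^{1+1/p}_{p,1}$, $1<p<\infty$, by Abels, Matioc and Walker \cite{AMW}.

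The global theory is most developed for two values of the viscosity ratio. When $\mu^+=\mu^-$, solutions are global under explicit slope bounds \cite{Cam1,Cam2} or for data that are small in critical Sobolev spaces \cite{CL,GL,AN}, while some large graphs turn over \cite{CCFGL}. The one-phase problem has a comparison principle, which yields global strong or viscosity solutions for large data \cite{DGN1,DGN2,AK,STT}; see \cite{CJK,AS} for regularity results on Hele-Shaw flows.

For two viscous fluids with $\mu^+\ne\mu^-$ there is no general comparison principle. Apart from explicit solutions \cite{How}, the scaling invariant global results that we know of bound the data by a constant of size at most one. Gancedo, Garc\'ia-Ju\'arez, Patel and Strain \cite{GGPS} treat medium-size data in the Wiener algebra. The closest work to ours is \cite{N}, where H.~Q.~Nguyen proves global well-posedness, with Lipschitz dependence on the data, when $\|\eta_0\|_{\B^1}\le\delta(d)$.

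We determine how large the ball in Nguyen's theorem can be as the contrast grows. As in \cite{N}, solutions are sought in the space $\cX_T$ of those $\eta\in C([0,T];\B^1)$ for which
\[
\|\eta\|_{\cX_T}=\|\eta\|_{\widetilde L^\infty([0,T];\B^1)}+\kappa\|\eta\|_{\widetilde L^1([0,T];\B^2)}<\infty .
\]

\begin{theo}\label{main}
Let $d\ge1$. There are $\delta,C>0$, depending only on $d$, with the following property. Let $R\in(0,\infty)$ satisfy
\begin{equation}\label{radius}
R\le\delta\Big(1+\Big|\log\frac{\mu^+}{\mu^-}\Big|\Big),
\end{equation}
which is no restriction in the one-phase problem. If $\|\eta_0\|_{\B^1}\le R$, then for every $T>0$ the problem \eqref{darcy} has a unique solution $\eta\in\cX_T$ with $\eta(0)=\eta_0$. It satisfies $g\ge e^{-C(1+R)}$ and
\[
\|\eta\|_{\cX_T}\le C_R\|\eta_0\|_{\B^1}.
\]
Any two such solutions satisfy
\[
\|\eta^1-\eta^2\|_{\cX_T}\le C_R\|\eta^1(0)-\eta^2(0)\|_{\B^1}.
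\]
The constant $C_R$ depends only on $d$ and $R$.
\end{theo}

This contains the main theorem of \cite{N}. No decay, periodicity or further regularity is assumed. The Rayleigh--Taylor condition is part of the conclusion, and the slope may be as large as a multiple of $R$. The next result shows that \eqref{radius} has the right order of growth.

\begin{theo}\label{sharp}
There are a smooth periodic function $f:\Rr\to\Rr$ and constants $K,\eps_0>0$ such that, for all $d\ge1$ and $0<\mu^+/\mu^-\le\eps_0$, the datum
\[
\eta_0(x)=K\log(\mu^-/\mu^+)\,f(x_1)
\]
has $g<0$ at some point. Moreover, there is no $T>0$ for which \eqref{darcy} has a Lipschitz solution map from a $\B^1$-neighborhood of $\eta_0$ into $\cX_T$.
\end{theo}

\begin{rema}
Reflection in $y$ gives the same statement when $\mu^-/\mu^+$ is small. The radius of the largest ball of global well-posedness is therefore comparable to $|\log(\mu^+/\mu^-)|$ whenever the contrast is large. We do not bound this radius from above at moderate contrast, and we do not track $C_R$.
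\end{rema}

\subsection{The method of proof}
We write \eqref{darcy} as $\p_t\eta=\kappa\cV_A(\eta)$ and compare it with the one-phase equation $A=1$. To reach the logarithm, every constant that multiplies $\eps$ has to be bounded by $e^{CR}$.

First, we bound $\cV_A$ in terms of $e^{C\cD}$, where $\cD$ essentially counts the dyadic scales at which $\Sigma$ is not flat. The constant in the exponent does not depend on the slope or on the viscosities. Gradient bounds for transmission problems are classical \cite{LV}, and we use a compactness step in the style of \cite{AL}; what we need here is the form of the constant.

Second, we show that the one-phase solution has $\cD\le C(1+R)$ at all times. The Baiocchi transform \cite{EJ} and a barrier of Caffarelli \cite{Caf} show that the interface is semiconvex. A semiconvex interface cannot look like a corner at more than $C(1+R)$ scales without moving too fast.

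Third, the two-phase solution solves the one-phase equation up to an error $e^{C(1+R)}\eps$. The one-phase comparison principle then controls the low frequencies of the difference for all time, and parabolic smoothing controls the high frequencies.

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:V} studies $\cV_A$ and constructs local solutions. Theorems \ref{main} and \ref{sharp} are proved in Sections \ref{sec:main} and \ref{sec:sharp}. Rescaling time and reflecting in $y$, we assume from now on that $\kappa=1$ and $0\le\eps\le1$. Thus $A=(1-\eps)/(1+\eps)\in[0,1]$. Unless stated otherwise, $c$ and $C$ depend only on $d$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Homogeneous Besov spaces and flatness}
Let $\D_j$ be the dyadic blocks of \cite{BCD}, and set $\|f\|_s=\sum_j2^{js}\|\D_jf\|_\infty$. We realize $\B^0$ as the space of uniformly convergent sums $v=\sum\D_jv$ with $\|v\|_0<\infty$, and $\B^1$ as the space of functions with gradient in $\B^0$. Finite sums of blocks are dense, modulo constants. If $\eta\in\B^1$, then $\na\eta$ is bounded and uniformly continuous, and $\eta(x+z)-\eta(x)=o(|z|)$ uniformly in $x$ as $|z|\to\infty$. We use the frequency envelopes
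\begin{gather*}
c_j=2^j\|\D_j\eta\|_\infty,\qquad \beta_j=\sum_{k\le j}2^{3(k-j)/4}c_k+\sum_{k>j}2^{(j-k)/4}c_k,\\
\beta_j^*=\sum_{k\le j}2^{3(k-j)/4}\beta_k+\sum_{k>j}\beta_k .
\end{gather*}
The definitions and Young's inequality give
\begin{equation}\label{env}
\beta_{j+1}\le2^{1/4}\beta_j,\qquad\sum_j\beta_j\le C\|\eta\|_1,\qquad\sum_j2^j(\beta_j^*)^2\le C\sum_j2^jc_j^2\le C\|\eta\|_1\|\eta\|_2 .
\end{equation}
Set
\[
\theta_j=\min(1,\beta_j),\qquad\cD(\eta)=\sum_j\theta_j,\qquad\cM(\eta)=(2+\|\eta\|_1)e^{\cD(\eta)} .
\]
Then $\cD(\eta+h)\le\cD(\eta)+C\|h\|_1$. We write $a\les b$ for $a\le(2+\|\eta\|_1)^Cb$.

Let $r_j=2^{-j}$, and let $p_j(x)$ be the mean of $\na\eta$ on $B(x,r_j)$. For real $\eta$, let $n_j(x)$ be the unit vector in the direction $(-p_j(x),1)$. The function $w(z)=r_j^{-1}(\eta(x+r_jz)-\eta(x))-p_j(x)\cdot z$ satisfies
\begin{equation}\label{flat}
|w(z)-w(z')|\le C\beta_j|z-z'|^{3/4}(1+|z|+|z'|),\qquad|p_{j+1}-p_j|\le C\beta_j .
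\end{equation}
To see this, take $j=0$. A block with $k\le0$ contributes at most $Cc_k\min(1,2^k\langle z\rangle)$ to $|\na w(z)|$. A block with $k>0$ has $C^{3/4}$ seminorm at most $C2^{-k/4}c_k$ and contributes at most $C2^{-k}c_k$ to $p_0$. The second inequality follows from the first by the divergence theorem.

\subsection{A maximum principle for dyadic blocks}
Let $\gamma_d=2/|S^d|$ and
\[
\Lambda_pf(x)=\gamma_d\,\mathrm{p.v.}\!\int\frac{f(x)-f(x+z)}{(|z|^2+(p\cdot z)^2)^{(d+1)/2}}\,dz,
\]
so that $\Lambda_0=|D_x|$. If $p$ depends on $x$, it is evaluated at the same point as $\Lambda_pf$. The following is a variant of the principle of Wang and Zhang \cite{WZ}.

\begin{lemm}\label{block}
Let $f=\D_jh\in W^{1,1}(0,T;L^\infty)$ be real, and suppose that
\[
\p_tf+b\cdot\na f+g\Lambda_pf-\nu\Delta f=F,
\]
where $\nu\ge0$, the coefficients are bounded, $g\ge g_0>0$ and $|p|\le L$. Then for a.e.\ $t$,
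\[
\tfrac{d}{dt}\|f\|_\infty+cg_0(1+L)^{-d-1}2^j\|f\|_\infty\le\|F\|_\infty.
\]
\end{lemm}
\begin{proof}
Take $j=0$. Let $\phi\ge0$ be a Schwartz function of integral one whose spectrum is so close to the origin that $\phi*f=0$. At a point where $f=\|f\|_\infty$ we have $\na f=0$, $\Delta f\le0$ and
\[
\Lambda_pf\ge c(1+L)^{-d-1}(f-\phi*f)=c(1+L)^{-d-1}\|f\|_\infty .
\]
If the supremum is not attained, these relations hold in the limit along a maximizing sequence, because the translates of $f$ are precompact in $C^2_{\rm loc}$. The same argument applies to $-f$.
\end{proof}

\subsection{The obstacle problem}
We use the following results of Caffarelli \cite{Caf} and Kinderlehrer and Nirenberg \cite{KN}; see also \cite{PSU}.

\begin{theo}\label{obstacle}
There is $\alpha=\alpha(d)\in(0,\frac18]$ with the following property. Let $W\ge0$ solve $\Delta W=1_{\{W>0\}}$ in $B_1\subset\Rr^{d+1}$, with $0\in\p\{W>0\}$.

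1) $|\na^2W|\le C$ in $B_{1/2}$.

2) Suppose that $W$ vanishes on the intersection of $B_1$ with a circular cone of vertex $0$ and half-angle $\pi/4$. Then $\p\{W>0\}\cap B_c$ is a smooth hypersurface, $W$ is smooth up to it, and its unit normal has $C^\alpha$ norm at most $C$.
\end{theo}

\section{The velocity operator in $\B^0$}\label{sec:V}
\subsection{Linearization and boundedness}
Let $\Gamma(z,h)=\gamma_d(z,h)(|z|^2+h^2)^{-(d+1)/2}$. A prime denotes the horizontal part of a vector. Fix a smooth radial $\chi\ge0$, supported in $\frac12\le|z|\le2$, with $\sum_k\chi(2^kz)=1$ for $z\ne0$. Let $\cE$ be the space of functions $g=g_\infty+v$, with $g_\infty$ constant and $v\in\B^0$, normed by $|g_\infty|+\|v\|_0$. Define
\begin{gather*}
U_k(x,s)=\int\chi(2^kz)\,\Gamma\big(z,\eta(x+z)-\eta(x)-s\big)\,g(x+z)\,dz,\\
\cK_\eta g=\sum_kN\cdot U_k(\cdot,0),\qquad b_j=\sum_{k\le j}U_k'(\cdot,0),\qquad (\cU_\eta g)(x,\eta(x)+s)=\sum_kU_k(x,s).
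\end{gather*}
Thus $\cU_\eta g$ is the gradient of a single layer potential. The expressions with $s=0$ also make sense for complex $\eta$ with $\|\operatorname{Im}\na\eta\|_\infty<\frac12$.

\begin{prop}\label{para}
Let $\eta\in\B^1$ satisfy $\|\operatorname{Im}\na\eta\|_\infty<\frac12$, and let $g\in\cE$. Then $\sum_k\|U_k(\cdot,0)\|_\infty\les\|g\|_\cE$. Moreover $\cK_\eta g\in\B^0$, and
\begin{gather}
\|\D_j\cK_\eta g\|_\infty\les\beta_j(\|b_j\|_\infty+\|g\|_\infty),\label{para1}\\
\|\D_j\cK_\eta g+(b_j\cdot\na+g\Lambda_{p_j})\D_j\eta\|_\infty\les\beta_j^2\|g\|_\infty+\beta_j\sum_k\min(1,2^{3(k-j)/4})\|\D_kg\|_\infty.\label{para2}
\end{gather}
\end{prop}
\begin{proof}
{\it Step 1.} By \eqref{flat}, replacing $\eta(x+z)-\eta(x)$ with $p_k\cdot z$ changes $U_k(x,0)$ by $\les\beta_k\|g\|_\infty$. The new kernel is smooth and odd, so its contribution is $\les\sum_l2^{-|k-l|}\|\D_lg\|_\infty$. This proves the first claim. By density we may now assume that $\eta$ and $g-g_\infty$ are finite sums of blocks.

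Let $\Phi(z,h)=\int_0^h\Gamma'(z,h')\,dh'$. Since $\Gamma$ is divergence-free,
\begin{equation}\label{divform}
N(x)\cdot\Gamma\big(z-x,\eta(z)-\eta(x)\big)=\dv_x\Phi\big(z-x,\eta(z)-\eta(x)\big).
\end{equation}
There is no mass at $x=z$, because $\Phi$ is even. Hence $\sum_{k\ge k_0}N\cdot U_k$ is the divergence of a bounded field plus a term that tends uniformly to zero as $k_0\to-\infty$. So $\cK_\eta g$ has no constant part, and \eqref{para1} will show that it lies in $\B^0$.

{\it Step 2.} By scaling and translation it suffices to consider $j=0$ at the point $0$, with $\eta(0)=0$. Let $\varphi$ be the kernel of $\D_0$, and write $p=p_0(0)$, $\beta=\beta_0$ and $\eta^\tau=p\cdot x+\tau w$, with $w$ as in \eqref{flat}. By \eqref{divform},
\[
(\D_0\cK_\eta g+b_0\cdot\na\D_0\eta)(0)=\int g(z)\Psi^1(z)\,dz,
\]
where, with $\chi_\le(z)=\sum_{k\le0}\chi(2^kz)$,
\[
\Psi^\tau(z)=-\int\na\varphi(x)\cdot\Big[\Phi\big(z-x,\eta^\tau(z)-\eta^\tau(x)\big)+\tau w(x)\chi_\le(z)\Gamma'(z,\eta^\tau(z))\Big]dx .
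\]
Note that $\Psi^0=0$. We claim that for $0\le\tau\le1$,
\begin{equation}\label{Psi}
|\p_\tau\Psi^\tau(z)|\les\beta\langle z\rangle^{-d-1},\qquad|\p_\tau^2\Psi^\tau(z)|\les\beta^2\langle z\rangle^{-d-1/4}.
\end{equation}
By \eqref{flat}, for $i=1,2$ the $i$-th $\tau$-derivative of the $\Phi$ term is
\[
\les\beta^i|z-x|^{1-d-i/4}(1+|x|+|z|)^i,
\]
which is locally integrable in $x$. This proves \eqref{Psi} for $|z|\le4$. Since $\varphi$ decays rapidly, it also disposes of the region $|x|\ge|z|/4$ when $|z|>4$.

We may therefore insert a smooth cutoff to $|x|\le|z|/2$. There the bracket equals
\begin{gather*}
\Phi(z-x,\eta^\tau(z)-p\cdot x)-\tau w(x)S,\\
S=\int_0^1\big[\Gamma'(z-x,\eta^\tau(z)-p\cdot x-s\tau w(x))-\Gamma'(z,\eta^\tau(z))\big]ds .
\end{gather*}
The $i$-th $\tau$-derivative of the first term is $w(z)^i$ times a function whose fourth derivatives in $x$ are $\les|z|^{-d-i-3}$. All moments of $\varphi$ vanish, so this term contributes $\les\beta^i|z|^{-d-1}$. Next, $|w(z)|\les|z|\min(1,\beta\langle z\rangle^{3/4})$ gives
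\[
|S|\les\langle x\rangle|z|^{-d-1},\qquad|\p_\tau S|+|\p^2_\tau S|\les\langle x\rangle^2|z|^{-d-1}\min(1,\beta|z|^{3/4}).
\]
Since $|w(x)|\le C\beta\langle x\rangle^2$, the claim follows.

{\it Step 3.} The first bound in \eqref{Psi} gives \eqref{para1}. It also shows that replacing $g(z)$ with $g(0)$ in $\int g\Psi^1$ costs at most the last term of \eqref{para2}. By the second bound,
\[
\Big|\int\Psi^1-\int\p_\tau\Psi^\tau|_{\tau=0}\Big|\les\beta^2.
\]
Finally, $\int\p_\tau\Psi^\tau|_{\tau=0}=-\Lambda_p\D_0\eta(0)$. Indeed, the left side of \eqref{divform}, with $\eta^\tau$ in place of $\eta$, has $\tau$-derivative
\[
\gamma_d\frac{\eta(z)-\eta(x)-(z-x)\cdot\na\eta(x)}{(|z-x|^2+(p\cdot(z-x))^2)^{(d+1)/2}}
\]
at $\tau=0$, and the term containing $\chi_\le$ is odd in $z$ at $\tau=0$.
\end{proof}

The map $\eta\mapsto\cK_\eta\in\mathcal L(\cE)$ is locally bounded, and each $U_k(x,0)$ is holomorphic in $\eta$. Hence this map is holomorphic.

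\begin{lemm}\label{layer}
Let $\eta\in\B^1$ and $g\in\cE$ be real. Then $\cU_\eta g$ is curl-free on $\Rr^{d+1}$, divergence-free in $\Omega^\pm$, and continuous up to $\Sigma$ from each side. It satisfies
\begin{equation}\label{jump}
(\cU_\eta g)^\pm\cdot N=\cK_\eta g\mp g,\qquad\cU_\eta g\to\mp g_\infty e\quad\text{uniformly as }y-\eta(x)\to\pm\infty,
\end{equation}
and $\|g\|_\infty+\sup_j\|b_j\|_\infty\les\|\cU_\eta g\|_\infty\les\|g\|_\cE$.
\end{lemm}
\begin{proof}
We have
\[
|U_k(x,s)-U_k(x,0)|\les2^k|s|\|g\|_\infty,\qquad |U_k(x,s)|\les(2^k|s|)^{-d}\|g\|_\infty .
\]
So $\sum_kU_k(x,s)$ differs from $\sum_{2^k|s|\le1}U_k(x,0)$ by $\les\|g\|_\infty$, and up to a small error the difference comes from the terms with $2^k|s|\sim1$. As $s\to0$, in these terms we may replace $\eta$ with its tangent plane and $g$ with $g(x)$, uniformly in $x$. As $|s|\to\infty$, we may replace $\eta$ with a constant and $g$ with $g_\infty$. The field of a uniformly charged plane then gives \eqref{jump}. The norm bounds follow from the same comparison and from \eqref{jump}. The remaining assertions hold for every single layer potential.
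\end{proof}

\subsection{Inversion}
Call a vector field \emph{piecewise harmonic} if it is bounded and is the gradient of a harmonic function in each of $\Omega^\pm$. Write $1_\pm$ for the indicator function of $\Omega^\pm$.

\begin{prop}\label{elliptic}
Let $\eta\in\B^1$ be real, $L=1+\|\na\eta\|_\infty$ and $\lambda\in[0,1]$. Let $G,H_1,H_2$ be piecewise harmonic. Suppose that, on $\Rr^{d+1}$,
\[
F=(1_-+\lambda1_+)G+H_1\ \text{ is curl-free},\qquad J=(\lambda1_-+1_+)G+H_2\ \text{ is divergence-free}.
\]
Then, with $G_\infty=\limsup_{|y-\eta(x)|\to\infty}|G|$,
\[
\|G\|_\infty\le Le^{C(1+\cD(\eta))}\big(\|H_1\|_\infty+\|H_2\|_\infty+G_\infty\big).
\]
\end{prop}
\begin{proof}
By homogeneity we may assume that $L(\|H_1\|_\infty+\|H_2\|_\infty+G_\infty)\le1$. For $X=(x,\eta(x))$, let $I_j(X)$ be the root mean square of $|G|$ on $B(X,r_j)$, and let $I_j^*=\sup_{k\le j,\,X}I_k(X)$. Then $I_{j+1}(X)\le CI_j(X)$, and $\|G\|_\infty\le C\sup_jI_j^*$ by the mean value property.

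Fix a radial mollifier $\zeta$ supported in $B_1$, and let $\zeta_j$ be its rescaling to $B(X,r_j)$. Define
\[
P_j(X)=(n_j\otimes n_j)\int F\zeta_j+(\mathrm{I}-n_j\otimes n_j)\int J\zeta_j .
\]
Our normalization gives $\limsup_{j\to-\infty}|P_j(X)|\le C$.

{\it Step 1.} With $m_j=\lceil\log_2(1/\theta_j)\rceil$, we show that
\begin{equation}\label{incr}
|P_{j+1}-P_j|\le C\min\big\{\theta_j(1+I^*_{j+m_j}),\ \theta_j^{1/2}(1+I_j^*)\big\}.
\end{equation}
This is trivial unless $\theta_j$ is small. Take $X=0$, $r_j=1$ and $n=n_j$. Replacing $n_{j+1}$ with $n$ costs $C\theta_j(1+I_j^*)$. Write $\zeta_{j+1}-\zeta_j=\Delta\psi$, with $\psi\in C_c^\infty(B_1)$ radial. For $\tau\perp n$, the equations for $F$ and $J$ give
\[
\int F\cdot n\,\Delta\psi=\int F\cdot\na\p_n\psi,\qquad\int J\cdot\tau\,\Delta\psi=\int J\cdot(\tau\Delta\psi-\na\p_\tau\psi).
\]
Let $\Xi$ be either of the two test fields on the right. It is orthogonal to harmonic gradients on each half-space $\{\pm Y\cdot n>0\}$. For the first field this holds because $\p_n\psi=0$ on $n^\perp$. For the second it holds because the field is divergence-free and tangent to $n^\perp$.

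By \eqref{flat}, $B_2\cap\{\pm Y\cdot n\ge h\}\subset\Omega^\pm$ for $h=C\theta_j$. On these two sets we may therefore replace $\Xi(Y)$ with $\Xi(Y)-\Xi(Y\mp hn)$, so they contribute at most $Ch(1+I_j^*)$. The remaining slab has measure at most $Ch$, and it is covered by $Ch^{-d}$ balls of radius $Ch$ centered on $\Sigma$. The integral of $|G|^2$ over it is thus at most $C\min\{h(I^*_{j+m_j})^2,(I_j^*)^2\}$. The Cauchy--Schwarz inequality gives \eqref{incr}. If $\theta_j=0$, the same argument shows that $P_{j+1}=P_j$.

{\it Step 2.} There is $\theta_*=\theta_*(d)>0$ such that
\begin{equation}\label{compact}
\theta_j\le\theta_*\ \text{ and }\ I_j^*\le2I_j(X)\quad\Longrightarrow\quad I_j(X)\le C(1+|P_j(X)|).
\end{equation}
Suppose not. After rescaling and dividing by $I_j(X)$, we obtain a sequence with $X=0$, $j=0$, $I_0(0)=1$ and $I_0^*\le2$, along which $\theta_0$, $P_0(0)$ and $L\|H_i\|_\infty$ tend to zero. We may assume that $\lambda$ and $n_0$ converge, the latter to a vector $n$, and that $G\rightharpoonup G_*$ in $L^2_{\rm loc}$. The domains $\Omega^\pm$ converge to the half-spaces $\{\pm Y\cdot n>0\}$.

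In these half-spaces $G_*=\na w^\pm_*$, with $w_*^\pm$ harmonic, and $w^-_*=\lambda w^+_*$ and $\p_nw^+_*=\lambda\p_nw^-_*$ on $n^\perp$. Let $Y^*$ be the mirror image of $Y$. Then $w_*^-(Y)-\lambda w_*^+(Y^*)$ and $\lambda w_*^-(Y)+w_*^+(Y^*)$ have zero Dirichlet and Neumann data, respectively. Their gradients have bounded averages on large balls, so both functions are affine, by reflection and Liouville's theorem. Hence $G_*^-=\lambda\tau+sn$ and $G_*^+=\tau+\lambda sn$ for some $\tau\perp n$ and $s\in\Rr$. The limit of $P_0(0)$ is $\frac12(1+\lambda^2)(\tau+sn)$, so $G_*=0$.

It remains to prove strong convergence, with no bound on $L$. Write $G=\na w^\pm$ in $\Omega^\pm$, and set
\[
f_1(x)=(w^--\lambda w^+)|_\Sigma,\qquad f_2(x)=(G^+-\lambda G^-)\cdot N .
\]
Then $|\na f_1|+|f_2|\le CL(\|H_1\|_\infty+\|H_2\|_\infty)\to0$. Let $w=1_-(w^--f_1)+1_+w^+$.

For $h=C\theta_0$, the convex set $O=B_3\cap\{y>p_0\cdot x+h/2\}$ lies in $\Omega^+$ and contains the translate of $\Omega^+\cap B_2$ by $he$. Normalize $w^+$ to have mean zero on $O$. Rellich's theorem gives $w^+\to0$ in $L^2(O)$, and integration along vertical segments gives
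\[
\|w^+\|_{L^2(\Omega^+\cap B_2)}\le\|w^+\|_{L^2(O)}+h\|G\|_{L^2(B_3)}\to0 .
\]
The function $(1_-+\lambda1_+)w$ is continuous across $\Sigma$, and its gradient tends weakly to zero. So $w\to0$ in $L^2(B_2)$.

For $\phi\in C_c^\infty(B_2)$, the boundary terms in Green's formula cancel, and
\[
\int_{\Omega^-}G\cdot\na(\phi^2w)+\int_{\Omega^+}(G-f_2e)\cdot\na(\phi^2w)=0 .
\]
Therefore $\int\phi^2|G|^2\to0$, which contradicts $I_0(0)=1$.

{\it Step 3.} Let $K$ be large, and set
\[
Q_j=\exp\Big(K\sum_{k\le j}\theta_k\Big),\qquad S=\sup_{j,X}\frac{I_j(X)}{Q_j}<\infty .
\]
Then $I_j^*\le SQ_j$. We shall prove that $S\le C$, so we may assume $S\ge1$. We claim that
\[
|P_{k+1}-P_k|\le CK^{2/3}\theta_kSQ_{k-1}\le CK^{-1/3}S(Q_k-Q_{k-1}).
\]
If $\theta_k\le K^{-4/3}$, then \eqref{env} gives $\sum_{l=k}^{k+m_k}\theta_l\le C\theta_k^{3/4}\le C/K$. So $Q_{k+m_k}\le CQ_{k-1}$, and we use the first bound in \eqref{incr}. Otherwise $\theta_k^{1/2}\le K^{2/3}\theta_k$, and we use the second bound with $I_k^*\le CI_{k-1}^*$. Summing the claim gives $|P_j|\le C+CK^{-1/3}SQ_j$.

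Choose $(j,X)$ with $I_j(X)\ge SQ_j/2$. Since $I_j(X)\le CSQ_{j-1}$, we have $K\theta_j\le C$. For $K$ large, \eqref{compact} applies and gives $SQ_j\le C+CK^{-1/3}SQ_j$. Fixing $K=K(d)$ large, we obtain $S\le C$. Hence $\|G\|_\infty\le Ce^{K\cD}$.
\end{proof}

\begin{prop}\label{resolvent}
For real $\eta\in\B^1$ and $A\in[0,1]$, the operator $1-A\cK_\eta$ is invertible on $\cE$. Its inverse has norm at most $\cM(\eta)^C$.
\end{prop}
\begin{proof}
Let $g\in\cE$ be real and $f=g-A\cK_\eta g$, so that $f_\infty=g_\infty$. Put $H=-\frac{1+\eps}2\cU_\eta f$. By \eqref{jump}, the field $(\eps1_-+1_+)\cU_\eta g+H$ is divergence-free, and $|g_\infty|\le2\|H\|_\infty$.

Let $M\le\cM^C$ be the constant of Proposition \ref{elliptic}. Set $s=\max(\sqrt\eps,\frac1{4M})$ and $G=(1_-+s^{-1}1_+)\cU_\eta g$. If $s=\sqrt\eps$, apply that proposition with $\lambda=s$, $H_1=0$ and $H_2=H/s$. Otherwise apply it with
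\[
\lambda=0,\qquad H_1=s1_+G,\qquad H_2=(\eps/s)1_-G+H/s,
\]
and absorb the resulting term $2sM\|G\|_\infty$. In both cases $\|\cU_\eta g\|_\infty\le CM^2\|H\|_\infty$. By \eqref{para1} and Lemma \ref{layer},
\[
\|g\|_\cE\les\|f\|_\cE+\|\cU_\eta g\|_\infty\le\cM^C\|f\|_\cE.
\]
This bound is uniform in $A$, so the method of continuity from $A=0$ gives invertibility.
\end{proof}

We now define
\[
\cV_A(\eta)=(1-A\cK_\eta)^{-1}\cK_\eta1\in\B^0,\qquad g=g_A[\eta]=1+A\cV_A(\eta),
\]
so that $\cV_A(\eta)=\cK_\eta g$. From now on $b_j$ is formed with this $g$.

\begin{coro}\label{velocity}
1) For $\eta\in\B^1$ real, the velocity in \eqref{darcy} exists and is unique. It is given by
\begin{equation}\label{u}
\mu^\pm u^\pm=\tfrac12\jr(\cU_\eta g\pm e),
\end{equation}
and \eqref{darcy} is equivalent to $\p_t\eta=\cV_A(\eta)$.

2) Let $\eta_*\in\B^1$ be real, $A_*\in[0,1]$ and $\cM=\cM(\eta_*)$. On the complex ball $|A-A_*|+\|\eta-\eta_*\|_1<\cM^{-C}$, the maps $\cV_A(\eta)\in\B^0$ and $b_j\in L^\infty$ are holomorphic and bounded, with bounds and Lipschitz constants at most $\cM^C$. On this ball,
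\begin{equation}\label{paraV}
\|\D_j\cV_A(\eta)+(b_j\cdot\na+g\Lambda_{p_j})\D_j\eta\|_\infty\le\cM^C\beta_j\beta_j^* .
\end{equation}
\end{coro}
\begin{proof}
1) The field $-\frac12\jr\,\cU_\eta g-\frac12(\rho^++\rho^-)e$ is the gradient of a continuous pressure. By \eqref{jump}, the velocities \eqref{u} vanish at infinity and satisfy $\mu^\pm u^\pm\cdot N=\mu^\pm\cV_A(\eta)$. When $A=1$, Proposition \ref{elliptic} with $\lambda=0$ and $G=1_+(\cU_\eta g+e)$ shows that the pressure is constant in $\Omega^+$. For uniqueness, let $u$ be the difference of two velocities, and apply the same proposition with $\lambda=\sqrt\eps$ and $G=(1_-+\lambda1_+)u$.

2) The first assertion follows from Proposition \ref{resolvent}, a Neumann series and Cauchy's estimates. By \eqref{para1}, $\|\D_kg\|_\infty\le\cM^C\beta_k$. So \eqref{paraV} follows from \eqref{para2}.
\end{proof}

By Lemma \ref{block}, a solution $\eta\in\cX_T$ with $g\ge g_0>0$ satisfies
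\begin{equation}\label{cj}
\tfrac d{dt}c_j+g_0\cM^{-C}2^jc_j\le\cM^C2^j\beta_j\beta_j^*,\qquad\cM=\cM(\eta(t)).
\end{equation}

\subsection{Contraction and local solutions}
\begin{prop}\label{contraction}
Let $\eta,h\in\B^1\cap\B^2$ be real, with $\|\eta\|_1\le M$. There is $C_M=C(d,M)$ such that, if $0<\sigma\le1/C_M$ and $\|h\|_1\le\sigma/2$, then
\[
\D_j\big(\cV_A(\eta+h)-\cV_A(\eta)\big)=-(b_j\cdot\na+g\Lambda_{p_j})\D_jh+R_j,
\]
where $b_j$, $g$ and $p_j$ are those of $\eta$, and
\[
\sum_j2^j\|R_j\|_\infty\le C_M\big(\sigma^{-1}\|\eta\|_2\|h\|_1+\sigma\|h\|_2\big).
\]
\end{prop}
\begin{proof}
For complex $z$ with $|z|\le\sigma/\|h\|_1$, set
\[
\Theta_j(z)=\D_j\cV_A(\eta+zh)+(b_j\cdot\na+g\Lambda_{p_j})\D_j(\eta+zh).
\]
The coefficients associated with $\eta+zh$ differ from those of $\eta$ by at most $C_M\sigma$. By \eqref{paraV} and \eqref{env},
\[
\sum_j2^j\|\Theta_j(z)\|_\infty\le C_M(\|\eta\|_2+\sigma|z|\|h\|_2).
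\]
Now apply Cauchy's formula on the circle $|z|=\sigma/\|h\|_1$ to $R_j=\Theta_j(1)-\Theta_j(0)$.
\end{proof}

This yields a stability estimate. Let $\nu\ge0$. Suppose that $\eta\in\cX_T$ solves
\[
\p_t\eta=\cV_A(\eta)+\nu\Delta\eta+f,\qquad\|\eta\|_{\cX_T}\le M,\qquad g_A[\eta]\ge1/M,
\]
and that $\eta+h$ solves the same equation without $f$. Apply Lemma \ref{block} to $\D_jh$, choose $\sigma$ small, sum in $j$ and use Gronwall's lemma. We find
\begin{equation}\label{stab}
\|h\|_{\cX_T}\le C_M\big(\|h(0)\|_1+\|f\|_{L^1([0,T];\B^1)}\big),
\end{equation}
provided that the quantity in parentheses is small in terms of $M$. The condition $\|h\|_1\le\sigma/2$ is propagated by continuity. The constants do not depend on $T$, $\nu$ or $A$.

\begin{prop}\label{local}
If $\eta_0\in\B^1$ and $\inf g_A[\eta_0]>0$, then there is a solution in $\cX_T$ for some $T>0$. A solution in $\cX_T$ with $\inf g>0$ is the only solution in $\cX_T$ with its initial datum.
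\end{prop}
\begin{proof}
Uniqueness follows from \eqref{stab}. For $0<\nu\le1$, the equation $\p_t\eta=\cV_A(\eta)+\nu\Delta\eta$ is semilinear, since $\cV_A:\B^1\to\B^0$ is Lipschitz on bounded sets. It has a solution $\eta^\nu\in C_t\B^1\cap L^1_t\B^2$, which persists as long as $\|\eta^\nu\|_1$ is bounded.

Let $\eta_\flat$ be a finite sum of blocks close to $\eta_0$. It is a stationary solution with source $-\cV_A(\eta_\flat)-\nu\Delta\eta_\flat$, which lies in $\B^1$ by \eqref{paraV}. By \eqref{stab}, there is $T>0$ such that, for all $\nu$ and all data near $\eta_\flat$, the solution $\eta^\nu$ exists on $[0,T]$ and is close to $\eta_\flat$ in $\cX_T$. The size of this neighborhood of $\eta_\flat$ can be chosen in terms of $\eta_0$ alone, so we may assume that it contains $\eta_0$.

If the datum also belongs to $\B^2$, then \eqref{stab} applied to translates bounds $\eta^\nu$ in $L^1_t\B^3$ uniformly in $\nu$. Applying \eqref{stab} with $f=(\nu'-\nu)\Delta\eta^{\nu'}$ then shows that $\eta^\nu$ is Cauchy in $\cX_T$ as $\nu\to0$. General data are reached by density and \eqref{stab}.
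\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}
We first show that scaling invariant H\"older bounds control the whole norm.

\begin{lemm}\label{continuation}
Let $\eta$ be a solution that belongs to $\cX_T$ for all $T<T_*$. Suppose that on $(0,T_*)$,
\[
\|\eta(t)\|_1\le M,\qquad g\ge1/M,\qquad c_j(t)\le M(2^jt)^{-\alpha}\quad\text{for all }j.
\]
Then $\|\eta\|_{\cX_T}\le C_M\|\eta_0\|_1$ for all $T<T_*$. If $T_*<\infty$, the solution extends beyond $T_*$.
\end{lemm}
\begin{proof}
In this proof the constants depend on $M$. We claim that
\begin{equation}\label{low}
c_j(t)\le Ce^{C2^jt}\beta_j(0).
\end{equation}
By scaling and translation it suffices to bound $\D_0\eta(0,t)$. Let $p$ be the mean of $\na\eta_0$ on $B_1$, and set $w=\eta-p\cdot x-a(t)$, where $a(0)=\eta_0(0)$. Define
\[
k(x,z)=\frac{\gamma_d\,g(z)}{(|z-x|^2+(\eta(z)-\eta(x))^2)^{(d+1)/2}}\ge0,\qquad k^\sharp(x,z)=\chi_\le(z-x)k(x,z).
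\]
Then
\[
\p_t\eta=\int\big(w(z)-w(x)-(z-x)\cdot\na w(x)\big)(k-k^\sharp)\,dz-b_0\cdot\na w+I(x),
\]
where $I(x)=\int(w(z)-w(x))k^\sharp\,dz$. Both integrals are summed over dyadic shells. Choose $a'(t)=I(0)$.

Let $\psi=\langle x\rangle^{7/4}$ and $S(t)=\max_x|w|/\psi$. By \eqref{flat}, $S(0)\le C\beta_0(0)$. We have $k^\sharp\le C\langle z-x\rangle^{-d-1}$, and
\[
|k^\sharp(x,z)-k^\sharp(0,z)|\le C|x||z|^{-d-2}\quad\text{for }|z|>4\langle x\rangle .
\]
Hence $|I(x)-I(0)|\le CS\psi(x)$. At a point where $w=S\psi$, the first two terms in $\p_t\eta$ are at most $CS\psi$, because $k-k^\sharp\ge0$ is supported in $|z-x|\le1$ and $b_0$ is bounded. The same argument applies to $-w$. So $S'\le CS$. Since $|\D_0\eta(0,t)|\le CS(t)$, we obtain \eqref{low}.

Integrating \eqref{cj} and using \eqref{env}, we get
\[
\|\eta\|_{\cX_T}\le C\|\eta_0\|_1+C\int_0^T\sum_j2^jc_j^2\,dt .
\]
For $K$ large in terms of $M$, the terms with $2^jt\ge K$ are absorbed by the left side. By \eqref{low}, the others contribute at most $C\sum_j\beta_j(0)\le C\|\eta_0\|_1$.

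Finally, each block is Lipschitz in time and $\sum_j\sup_tc_j<\infty$. So if $T_*<\infty$, then $\eta(t)$ converges in $\B^1$ as $t\to T_*$, and Proposition \ref{local} applies to the limit.
\end{proof}

\subsection{The one-phase problem}
Let $\eta\in\B^1$ be real and $g=g_1[\eta]$. By Corollary \ref{velocity}, there is a Lipschitz function $q=q[\eta]$ with $\na q=-\frac12(\cU_\eta g+e)$ and $q=0$ in $\Omega^+$. It is harmonic in $\Omega^-$ and $C^1$ up to $\Sigma$. It satisfies
\begin{equation}\label{q}
\na q=-gN/|N|^2\ \text{ on }\Sigma,\qquad\Delta q=g\,dx|_\Sigma,\qquad\na q\to-e\ \text{ as }y-\eta(x)\to-\infty .
\end{equation}
A bounded subharmonic function on $\Rr^{d+1}$ that vanishes on an open cone is nonpositive, by the mean value inequality on large balls. Applying this to $(-q)_+$, we find $q>0$ in $\Omega^-$. If $\eta^1\le\eta^2$, apply it to $(q[\eta^1]-(1+\tau)q[\eta^2])_+$ and let $\tau\downarrow0$. This gives $q[\eta^1]\le q[\eta^2]$. Consequently $\cV_1(\eta^1)\le\cV_1(\eta^2)$ at every point where $\eta^1=\eta^2$.

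\begin{lemm}\label{comparison}
Let $\eta^1,\eta^2\in C([0,T];\B^1)$, with $\p_t\eta^i\in C([0,T];L^\infty)$. If $\p_t\eta^1\le\cV_1(\eta^1)$, $\p_t\eta^2\ge\cV_1(\eta^2)$ and $\eta^1(0)\le\eta^2(0)$, then $\eta^1\le\eta^2$.
\end{lemm}
\begin{proof}
The function $\phi=\langle x\rangle^{1/2}$ belongs to $\B^1$. Let $m(t)=\max_x(\eta^1-\eta^2-\tau\phi)$, with $\tau>0$ small. At a maximum point,
\[
\cV_1(\eta^1)\le\cV_1(\eta^2+\tau\phi)\le\cV_1(\eta^2)+O(\tau).
\]
So $m'\le O(\tau)$, and we let $\tau\to0$.
\end{proof}

The next lemma is a form of Hopf's lemma in which the exponent is linear in the norm.

\begin{lemm}\label{hopf}
We have $g_1[\eta]\ge e^{-C(1+\|\eta\|_1)}$.
\end{lemm}
\begin{proof}
We work at $x=0$, with $\eta(0)=0$. Let $s_k=C\beta_k$ be such that $|\eta(z)-p_k\cdot z|\le s_kr_k$ for $|z|\le8r_k$, and $|p_{k+1}-p_k|\le s_k$. Set
\[
Z_k=-s_kr_ke,\qquad\ell_k(Y)=(Z_k-Y)\cdot n_k,\qquad Y_k=Z_k-r_kn_k .
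\]
The convex set $T_k=\{(z,y):|z|<8r_k,\ \ell_k>0\}$ lies in $\Omega^-$ and contains $B(Y_k,r_k)$. Let $a_k$ be the infimum of $q/\ell_k$ on $B(Z_k,2r_k)\cap\{\ell_k>0\}$. Hopf's lemma in a half-ball gives
\[
cq(Y_k)/r_k\le a_k\le q(Y_k)/r_k.
\]
By \eqref{q}, $\liminf_{k\to-\infty}a_k\ge c$ and $\limsup_{k\to\infty}a_k\le g(0)$. By \eqref{env}, it suffices to show that $a_{k+1}\ge e^{-Cs_k}a_k$.

Suppose that $s_k$ is small. On $B(Z_{k+1},\frac32r_k)\cap\{\ell_{k+1}>0\}$, the harmonic function $q-a_k\ell_{k+1}$ is at least $-Ca_ks_kr_k$, and it is nonnegative on the flat part of the boundary. It is therefore at least $-Ca_ks_k\ell_{k+1}$ in the half-ball of radius $r_k$. So $a_{k+1}\ge(1-Cs_k)a_k$.

Suppose now that $s_k\ge c$. Lower the ball $B(Y_{k+1},r_{k+1})$ by $5s_kr_k$. It stays in $T_{k+1}$ and ends up inside $T_k$, where its center can be moved to $Y_k$ along a segment. So $Y_{k+1}$ and $Y_k$ are joined by a Harnack chain of at most $Cs_k$ balls, and again $a_{k+1}\ge e^{-Cs_k}a_k$.
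\end{proof}

\begin{prop}\label{onephase}
Let $R\ge1$ and $\|\eta_0\|_1\le R$. The one-phase problem has a global solution $\bar\eta$ with datum $\eta_0$. For all $t>0$ and all $j$,
\[
g_1[\bar\eta(t)]\ge e^{-CR},\qquad c_j(t)\le e^{CR}(2^jt)^{-\alpha},\qquad\cM(\bar\eta(t))\le e^{CR}.
\]
\end{prop}
\begin{proof}
By Lemma \ref{hopf} and Proposition \ref{local} there is a local solution. In view of Lemma \ref{continuation}, it suffices to prove the three bounds on its interval of existence. Below, $M$ denotes a quantity of the form $e^{CR}$ that may increase from one step to the next.

{\it Step 1: slope and speed.} Let $h=\bar\eta+t$, so that $\p_th=g$. At time zero $1/M\le g\le M$, by Lemma \ref{hopf} and Corollary \ref{velocity}. Applying Lemma \ref{comparison} to translates of $\bar\eta$ in space and in time, we obtain
\begin{equation}\label{speed}
1+\|\na h\|_\infty\le L:=1+\|\na\eta_0\|_\infty\le CR,\qquad1/M\le\p_th\le M.
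\end{equation}
Let $D_t=\{y<h(x,t)\}$ and $q(t)=q[h(t)]$. The maximum principle for $\p_yq$ and \eqref{q} give $q\ge(h-y)/M$ in $D_t$. By scaling we only need to consider $t=1$. We write $h$, $q$ and $D$ for the objects at that time.

{\it Step 2: semiconvexity.} By \eqref{q}, $\Delta q(t)=\p_t1_{D_t}$, and $q(t)$ increases with $t$. So $W=\int_0^1q(t)\,dt$ satisfies
\[
\Delta W=1_D-1_{D_0},\qquad\{W>0\}=D,\qquad W\le q .
\]
Take a point of $\p D$ as the origin. By \eqref{speed}, $W$ solves the obstacle problem in $B_\varrho$, with $\varrho=1/(2LM)$. Since $\p D$ is $C^1$, Theorem \ref{obstacle} at small scales shows that $h$ is smooth and that $W$ is smooth up to $\p D$. On $\p D$ we have $\na^2W=N\otimes N/|N|^2$.

Let $\xi$ be a unit vector and $Y_0\in D\cap B_{\varrho/4}$. The function
\[
q-W+c\varrho^2\p_\xi^2W+\frac{|Y-Y_0|^2}{2(d+1)}
\]
is harmonic in $D\cap B_{\varrho/2}$ and nonnegative on $\p D$. If $c$ is small, it is also nonnegative on $\p B_{\varrho/2}$, by Theorem \ref{obstacle}. Evaluating it at $Y_0$ gives $\p_\xi^2W\ge-C\varrho^{-2}q$ in $D\cap B_{\varrho/4}$.

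Near the origin, $W=(h-y)^2\Theta$ with $\Theta$ smooth and $\Theta(0)=\frac12|N|^{-2}$. For a unit vector $\omega\in\Rr^d$, take the tangent vector $\xi=(\omega,\omega\cdot\na h(0))$. As $s\downarrow0$,
\[
\p_\xi^2W(-se)=s|N|^{-2}\p_\omega^2h(0)+O(s^2),\qquad q(-se)=s|N|^{-2}g(0)+o(s).
\]
Therefore $\na^2h\ge-M$ at every point.

{\it Step 3: a flat scale.} Let $n$ be the upward unit normal at the origin. By Step 2, $D$ contains the ball $B^*$ of radius $1/(2M)$ that is tangent to $n^\perp$ at the origin, and $h(x)-y\ge M|Y|^2/2$ for $Y=(x,y)\in\p B^*$. Set
\[
I(r)=\int_{\p B^*\setminus B_r}q(Y)|Y|^{-d-1}dS .
\]
For $r\le c/M$, the lower bound on $q$ from Step 1 gives $I(2r)\ge c/M$. Poisson's formula in $B^*$ gives
\begin{equation}\label{poisson}
I(2r)\le Cq(-rn)/r .
\end{equation}
Letting $r\to0$, we find $I(0)\le CM$.

Call $r\le c/M$ \emph{open} if $B(Y,r/10)\subset D$ for some $Y\in n^\perp$ with $|Y|=r$. In that case a Harnack chain of bounded length in $B^*\cup B(Y,r/10)$ shows that $q\ge cq(-rn)$ on $B(Y,r/20)$. This ball meets $\p B^*$ in a set of measure at least $cr^d$. By \eqref{poisson},
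\[
I(r/2)\ge(1+c)I(2r).
\]
Hence at most $C\log M$ of the scales $4^{-i}c/M$ are open. In particular there is a scale $r\in[M^{-C},c/M]$ that is not open.

{\it Step 4: regularity.} The set $K=\{y\ge h(x)+M|x|^2/2\}$ is convex, is contained in $D^c$, and lies above $n^\perp$. It comes within $r/9$ of every point of the sphere $n^\perp\cap\p B_r$. By convexity, the projection of $K\cap\{Y\cdot n\le r/9\}$ to $n^\perp$ contains the disc of radius $r/2$. Since $0\in K$, the set $K$ contains a graph
\[
\{Y'+\phi(Y')n:\ Y'\in n^\perp,\ |Y'|<r/2\},
\]
with $\phi$ convex and $0\le\phi(Y')\le\frac29|Y'|$.

Let $Z=Y'+sn$, with $|Y'|\le s\le r/(10L)$, and let $v=e+n/L$. Then $v\cdot n\ge1/L$ and $|v|\le2$. So the ray $Z-\tau v$, $\tau\ge0$, crosses this graph. By \eqref{speed}, $D^c+\tau v\subset D^c$, and hence $Z\in D^c$. Thus $W$ vanishes on a cone of half-angle $\pi/4$ up to the scale $r/(10L)\ge M^{-C}$. Theorem \ref{obstacle} gives $[\na h]_{C^\alpha}\le M^C$. Undoing the scaling, we obtain the bound on $c_j(t)$.

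{\it Step 5.} By \eqref{speed}, we also have $c_j(t)\le c_j(0)+CM2^jt$. Consequently
\[
\beta_j(t)\le\beta_j(0)+M\min\big(2^jt,(2^jt)^{-1}\big)^\alpha .
\]
Summing gives $\|\bar\eta(t)\|_1\le CM$ and $\cD(\bar\eta(t))\le CR+C\log M\le CR$.
\end{proof}

\subsection{The two-phase problem}
\begin{prop}\label{twophase}
There is $C_*=C_*(d)$ such that, if $R\ge1$, $\|\eta_0\|_1\le R$ and $\eps\le e^{-C_*R}$, then the solution $\eta$ is global. It satisfies $g\ge e^{-CR}$ and $\|\eta\|_{\cX_T}\le C_R\|\eta_0\|_1$ for all $T$.
\end{prop}
\begin{proof}
Let $\bar\eta$ be the one-phase solution with the same datum. By Proposition \ref{onephase}, Corollary \ref{velocity} and \eqref{cj}, we can fix $M=e^{CR}$, larger than any given dimensional constant, with the following property. If $\eps\le M^{-3}$, then $\inf g_A[\eta_0]>0$. Moreover, on any interval $[0,T]$ where
\begin{equation}\label{boot}
\|\eta(t)-\bar\eta(t)\|_1\le M^{-3},
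\end{equation}
we have
\begin{gather}
\|\eta\|_1\le M,\qquad g\ge1/M,\qquad\|\cV_A(\eta)-\cV_1(\eta)\|_\infty\le M\eps,\label{b1}\\
\tfrac d{dt}c_j+M^{-1}2^jc_j\le M2^j\big((2^jt)^{-\alpha}+M^{-3}\big)\beta_j .\label{b2}
\end{gather}
In \eqref{b2} we used that $\beta_j^*[\eta]\le\beta_j^*[\bar\eta]+C\|\eta-\bar\eta\|_1$. We now improve \eqref{boot}.

By \eqref{b1}, $\eta-M\eps t$ is a subsolution and $\eta+M\eps t$ is a supersolution of the one-phase equation. Lemma \ref{comparison} gives
\begin{equation}\label{close}
\|\eta(t)-\bar\eta(t)\|_\infty\le M\eps t .
\end{equation}

For the high frequencies, fix $K\ge1$ and set
\[
w(s)=\min(s,K)^\alpha,\qquad S=\sup_{j,\,t\le T}w(2^jt)c_j(t)<\infty.
\]
Then $w(2^jt)\beta_j(t)\le CS$. If $2^jt\le M^{3/\alpha}$, then $w(2^jt)c_j(t)\le M^4$. Otherwise, integrating \eqref{b2} from $t/2$ to $t$ gives
\[
w(2^jt)c_j(t)\le CS\big(e^{-2^jt/(2M)}+M^{-1}\big)\le S/2 .
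\]
So $S\le M^4$. Letting $K\to\infty$, we obtain
\begin{equation}\label{high}
c_j(t)\le M^4(2^jt)^{-\alpha}.
\end{equation}

Now use \eqref{close} for $2^jt\le M^{8/\alpha}$. For the other $j$, use \eqref{high} and Proposition \ref{onephase}. This yields
\[
\|\eta(t)-\bar\eta(t)\|_1\le CM^{1+8/\alpha}\eps+CM^{-4}\le\tfrac12M^{-3},
\]
provided that $\eps\le M^{-5-8/\alpha}=:e^{-C_*R}$. By continuity, \eqref{boot} holds as long as the solution exists, and hence so do \eqref{b1} and \eqref{high}. Lemma \ref{continuation} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\eps\le e^{-C_*}$. If $\delta$ is small, then \eqref{radius} implies $\eps\le e^{-C_*\max(R,1)}$, and Proposition \ref{twophase} applies.

If $\eps>e^{-C_*}$, then $R\le\delta(1+C_*)$ is small, and we are in the setting of \cite{N}. In our notation, $g\ge\frac12$ as long as $\|\eta\|_1$ is small, and \eqref{cj} and \eqref{env} give
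\[
\|\eta\|_{\cX_T}\le C\|\eta_0\|_1+C\|\eta\|_{\cX_T}^2.
\]
So the solution is global and $\|\eta\|_{\cX_T}\le C\|\eta_0\|_1$.

Uniqueness is part of Proposition \ref{local}. By \eqref{stab}, the solution map is locally Lipschitz on the ball $\|\eta_0\|_1\le R$, with a constant that depends only on $d$ and $R$. The ball is convex, so the map is Lipschitz on it.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{sec:sharp}
\subsection{Failure of the Rayleigh--Taylor condition}
Let $f$ be smooth, even and $4$-periodic, with $f=0$ on $[0,1]$ and $f$ strictly decreasing on $[1,2]$. Let $\eta_0=Hf(x_1)$, where $H=K\log(1/\eps)$. The viscous fluid then forms tall blocks. Near the top of a block its motion is driven by the other fluid, which flows around the corners.

By uniqueness, $g=g_A[\eta_0]$ and $\cU_{\eta_0}g$ have the symmetries of $\eta_0$. We therefore work in the strip $\{(x,y):0<x<2\}$, where $x=x_1$. Let $\mu=1_-+\eps1_+$. By \eqref{jump}, the field $\mu^{-1}(\cU_{\eta_0}g+e/A)$ is divergence-free and tangent to the sides of the strip. Its flux through $\Sigma$ has density $(1+1/A)g$, and its total flux is positive. So its normalized stream function $\psi$ is Lipschitz and satisfies
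\[
\dv(\mu\na\psi)=0,\qquad\psi(0,y)=0,\qquad\psi(2,y)=1.
\]
Moreover, $\frac d{dx}\psi(x,\eta_0(x))$ is a positive multiple of $g(x)$.

Suppose that $g\ge0$ along a sequence $\eps\to0$. Then $\psi$ is nondecreasing along $\Sigma$. We derive a contradiction when $K$ is large.

{\it Step 1.} Since $\mu$ is nonincreasing in $x$, we have $\int_0^2\mu\phi^2dx\le C\int_0^2\mu(\p_x\phi)^2dx$ whenever $\phi(0)=0$. Fix a small absolute constant $\gamma\in(0,\frac12)$. Testing the equation with $e^{-2\gamma|y|}\min(\psi,0)$ and $e^{-2\gamma|y|}(\psi-1)_+$ gives $0\le\psi\le1$. Testing it with $e^{-2\gamma|y|}(\psi-(2x-3)_+)$ gives
\begin{equation}\label{en}
\iint\mu e^{-2\gamma|y|}|\na\psi|^2\le C\iint_{x>3/2}\mu e^{-2\gamma|y|}\le C(\eps+e^{-cH})\le C\eps
\end{equation}
for $K$ large.

Next, let $\Theta=\vartheta(x)e^{-|y|/2}$, where $\vartheta$ is smooth, $\vartheta=\sin x$ on $[0,\frac32]$ and $\vartheta(2)=0$. By the equation and \eqref{en},
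\[
\iint_{\Omega^-}\na\psi\cdot\na\Theta=-\eps\iint_{\Omega^+}\na\psi\cdot\na\Theta=O(\eps).
\]
For $x\le\frac32$ we have $-\Delta\Theta=\frac34\Theta$ in $\Omega^-$, and $\na\Theta\cdot N\ge0$ on $\Sigma$ when the gradient is taken from $\Omega^-$. The part of $\Omega^-$ with $x>\frac32$ lies in $\{y<-cH\}$. So, for $K$ large, Green's formula gives
\begin{equation}\label{L1}
\iint_{\Omega^-\cap\{x<3/2\}}\psi\,\Theta\le C\eps .
\end{equation}

{\it Step 2.} Near $P=(1,0)$, the curve $\Sigma$ is a $1$-Lipschitz graph in coordinates rotated by $\pi/4$. It converges uniformly to the boundary of the quadrant $Q=\{x<1,\ y<0\}$.

By \eqref{en}, a subsequence of $\psi|_{\Omega^+}$ converges weakly in $H^1_{\rm loc}$ to a harmonic function $\psi^+\ge0$ outside $Q$. This function vanishes on $\p Q$ and equals $1$ on $\{x=2\}$. With $r$ the distance to $P$, separation of variables in the sector of angle $3\pi/2$ gives
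\[
\p_n\psi^+=a\,r^{-1/3}+O(1)\quad\text{on }\p Q,\qquad a>0,
\]
where $n$ points out of $Q$.

The function $\eps^{-1}\psi|_{\Omega^-}$ has the same normal derivative on $\Sigma$ as $\psi|_{\Omega^+}$, and this derivative is locally bounded in $H^{-1/2}$. By \eqref{L1}, the function is also bounded in $L^1$ near $P$. The local energy estimate for the Neumann problem on uniformly Lipschitz domains therefore bounds it in $H^1$ near $P$. A weak limit $\psi^-$ is harmonic in $Q$ near $P$, satisfies $\p_n\psi^-=\p_n\psi^+$, and has a trace that is monotone along $\p Q$.

Let $\omega\in[-\frac\pi4,\frac\pi4]$ be the angle from the bisector of $Q$. The function $\psi^-+3ar^{2/3}\cos(2\omega/3)$ has bounded Neumann data, so it is log-Lipschitz by reflection. Hence
\[
\psi^-=\psi^-(P)-3ar^{2/3}\cos(2\omega/3)+O(r|\log r|).
\]
The trace thus has a strict local maximum at $P$, which contradicts monotonicity. So $g$ takes a negative value for all small $\eps$.

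\subsection{Failure of Lipschitz dependence}
Let $g_A[\eta_0](x_0)<0$. Suppose that $\eta\in\cX_T$ solves the problem with datum $\eta_0$. Suppose also that for all small $h_0$ there is a solution $\eta+h$ with datum $\eta_0+h_0$ and $\|h\|_{\cX_T}\le C\|h_0\|_1$. Constants may now depend on $\eta$.

Choose a smooth cutoff $\zeta$ with $\zeta(x_0)=1$, such that $g<0$ on its support for small times. Let $j\ge1$ and $\phi=\zeta\D_jh$. Splitting the integral that defines the commutator at $|z|=2^{-j}$ gives $\|[\Lambda_p,\zeta]\D_jh\|_\infty\le Cj\|\D_jh\|_\infty$. By Proposition \ref{contraction},
\[
\|\p_t\phi+b_j\cdot\na\phi+g\Lambda_{p_j}\phi\|_\infty\le\|R_j\|_\infty+Cj\|\D_jh\|_\infty .
\]
At a maximum point of $|\phi|$ we have $\phi\,\Lambda_{p_j}\phi\ge0$ and $g<0$. So for small times,
\[
\tfrac d{dt}\|\phi\|_\infty\ge-\|R_j\|_\infty-Cj\|\D_jh\|_\infty .
\]
On the other hand, $\int_0^\tau2^{2j}\|\phi\|_\infty\,dt\le C\|h_0\|_1$. Combining the two bounds, for small $\tau$ and $\sigma$, we get
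\[
2^j\|\phi(0)\|_\infty\le C\|h_0\|_1\Big(\frac{2^{-j}}\tau+j2^{-j}+\sigma+\frac1\sigma\int_0^\tau\|\eta\|_2\,dt\Big).
\]
Take $h_0$ to be a small multiple of $\cos(2^j\xi\cdot(x-x_0))$, where the symbol of $\D_0$ does not vanish at $\xi$. The left side is then at least $c\|h_0\|_1$. Choosing $\sigma$ small, then $\tau$ small, and then $j$ large, we reach a contradiction. This completes the proof of Theorem \ref{sharp}.\qed

\end{document}
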